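\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\S}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\parindent 0pc
\parskip 6pt

\title[Rigidity of Ginzburg--Landau minimizers in $\R^4$]{Rigidity of entire minimizers of the Ginzburg--Landau system in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an entire local minimizer of the complex Ginzburg--Landau energy in $\R^4$ with the natural energy growth is a constant or the planar vortex, although $\R^4$ contains many non-flat area-minimizing surfaces. We deduce that the zero sets of minimizers in four-dimensional domains are smooth.
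\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the symmetry of entire solutions of
\begin{equation}\tag{$P$}\label{P}
\begin{cases}
-\Delta u_1=u_1-u_1^3-\Lambda u_1u_2^2\\
-\Delta u_2=u_2-u_2^3-\Lambda u_1^2u_2
\end{cases}\qquad\text{in }\R^N
\end{equation}
at the critical coupling $\Lambda=1$. For positive solutions, Farina, Sciunzi and Soave \cite{FSS} proved Gibbons' conjecture when $\Lambda>1$ and a Liouville theorem when $0<\Lambda<1$. They left open the case $\Lambda=1$, $N\ge3$. At this value the wells of the potential merge into a circle, and $u=u_1+iu_2$ solves the Ginzburg--Landau equation $-\Delta u=(1-|u|^2)u$, with energy
\[
E(u;\Omega)=\int_\Omega\frac12|\nabla u|^2+W(u),\qquad W(u)=\frac14(1-|u|^2)^2 .
\]
Positive solutions are then constant (Proposition \ref{pos} below). The role of the domain wall passes to the radial \emph{vortex} $U:\C\to\C$ of degree one, and the symmetry problem becomes a problem in codimension two. We call \emph{planar vortex} a map $U(\Pi(x-x_0))$, where $\Pi:\R^N\to\C$ is an orthogonal projection followed by a linear isometry.

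The direct analogue of Gibbons' conjecture is false, because of the helical solutions of \cite{DDMR}; see \cite{CP} for another non-planar solution. The natural class is therefore that of \emph{local minimizers}, namely maps that minimize $E$ under compactly supported perturbations. For the Allen--Cahn equation these are one-dimensional when $N\le7$, by Savin's theorem \cite{Sav}. For the Ginzburg--Landau equation they are classified when $N=2$ \cite{Mi,Sa2,Sh}; see \cite{St} for stable solutions in the plane. For $N\ge3$, the rigidity results we know from the literature conclude that $u$ is constant. Farina \cite{Fa} proved this for $N=3,4$ when $|u|\to1$ at infinity. Sandier and Shafrir \cite{SaSh} for $N=3$, and Pigati and Stern \cite{PS} for all $N$ and all solutions, proved it when the energy grows at a smaller rate than that of the planar vortex.

At large scales minimizers concentrate on area-minimizing currents of codimension two \cite{ABO,LR}. In $\R^4=\C^2$ every holomorphic curve is area-minimizing, so the analogy with minimal surfaces predicts non-planar minimizers. For the self-dual magnetic model they do exist \cite{LMWW}, and rigidity is known for minimizers whose density at infinity is close to one \cite{DHP}. Is there, for \eqref{P}, a minimizer modelled on $\{z_1z_2=0\}$, or on some other nonlinear curve? Our main result says that there is none.

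\begin{theorem}\label{main}
Let $u:\R^4\to\C$ be a local minimizer of $E$ such that
\begin{equation}\tag{$h$}\label{h}
\liminf_{R\to\infty}\frac{E(u;B_R)}{R^2\log R}<\infty .
\end{equation}
Then $u$ is a constant of modulus one or a planar vortex.
\end{theorem}

For the planar vortex the limit in \eqref{h} is $\pi^2$. No bound on its value is assumed. Here and below $B_r$ is a ball in $\R^4$, $D_r$ is a disc in $\C$, and $E_\eps$ is the energy with density $e_\eps(v)=\frac12|\nabla v|^2+\eps^{-2}W(v)$.

As a consequence, vortex surfaces in dimension four neither cross nor branch, even when their limit does.

\begin{cor}\label{reg}
Let $u_\eps$ be local minimizers of $E_\eps$ in an open set $\Omega\subset\R^4$, with $E_\eps(u_\eps;\Omega)\le C|\log\eps|$, and let $\Omega'\Subset\Omega$ be open. For small $\eps$, the differential of $u_\eps$ has rank two at every zero in $\Omega'$. In particular $\{u_\eps=0\}\cap\Omega'$ is a smooth embedded surface.
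\end{cor}

\begin{remark}
1) Adding a dummy variable gives the analogue of Theorem \ref{main} in $\R^3$, with $R\log R$ in \eqref{h}.

2) We do not know whether \eqref{h} holds for every local minimizer in $\R^4$, and we do not treat $N\ge5$.
\end{remark}

We also record the answer to the question of \cite{FSS} on positive solutions. Its proof is elementary.

\begin{prop}\label{pos}
For $\Lambda=1$ and any $N$, every solution of \eqref{P} with $u_1,u_2>0$ is constant.
\end{prop}

The reason for Theorem \ref{main} lies in the second term of the energy. Along a holomorphic curve $\{f=0\}$, the energy per unit area is $\pi|\log\eps|-\pi\log|\nabla f|$, up to a constant. Replacing $z_1z_2$ by $z_1z_2-c$ in the unit ball costs $O(|c|^2|\log\eps|)$ and gains $\pi^3|c|$. So a crossing tends to open at every scale, which an entire solution cannot afford. Multiple planes are harder, since the repulsion between sheets can balance their curvature along a braid. We exclude them by the same substitution, applied to a polynomial in one variable whose roots are the sheets.

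Several earlier ideas enter the proof. The overall scheme is that of an epiperimetric inequality \cite{Wh}. The functional of Section \ref{s4} is a version for multi-valued functions \cite{DS} of the filament energy of \cite{CJ,dPK}. Its analysis uses Marchal's averaging \cite{Ma} and a case of the signature computation for twisted cohomology \cite{DM}. Section \ref{s3} combines the harmonic approximation of \cite{Al} (see also \cite{DHP,Wa}) with the scaling argument of \cite{Si}.

\textbf{Structure of the paper.} In Section \ref{s2} we define the density at infinity $d\in\mathbb N$ and estimate the phase. Section \ref{s3} gives the regularity of a single sheet. Sections \ref{s4} and \ref{s5} show that on suitable large spheres the vortex set consists of $d$ separate circles. In Section \ref{s6} we prove that $d\le1$, and in Section \ref{s7} we complete the proofs of Theorem \ref{main} and Corollary \ref{reg}. Proposition \ref{pos} is proved in Section \ref{s8}.

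\section{Universal bounds and blow-down}\label{s2}

Entire solutions are smooth and satisfy $|u|\le1$ \cite[Theorem 1.3]{FSS}, so all their derivatives are bounded. Set $F_x(s)=e^{-2s}E(u;B_{e^s}(x))$ and $F=F_0$. The Pohozaev identity gives the monotonicity formula
\begin{equation}\label{mono}
F'(s)=R^{-1}\int_{\pa B_R}|\pa_ru|^2+2R^{-2}\int_{B_R}W(u),\qquad R=e^s .
\end{equation}
We write $jv=v_1dv_2-v_2dv_1$, and regard $Jv=\frac12\,d\,jv$ as a current of codimension two. We use the following known facts.

\textbf{(K1)} \cite{Mi,Sa2} $U$ is a local minimizer in the plane, $1-|U|=O(|w|^{-2})$, and $E(U;D_r)=\pi\log r+c_U+O(r^{-2})$.

\textbf{(K2)} \cite{Je,Sa1} Let $\Omega$ be a planar domain, or a flat cylinder of girth at least $Cr$. If $|v|\ge\frac12$ within distance $r$ of $\pa\Omega$ and $v$ has total degree $m$ on $\pa\Omega$, then $E_\eps(v;\Omega)\ge\pi|m|\log(r/\eps)-C_m$.

\textbf{(K3)} \cite{ABO,JS} Suppose that $E_\eps(v_\eps)=O(|\log\eps|)$ locally. Along a subsequence, $Jv_\eps\to\pi T$ in the flat norm, where $T$ is an integral cycle, and $e_\eps(v_\eps)/(\pi|\log\eps|)\rightharpoonup\mu\ge\|T\|$. In a cube, every integral cycle arises in this way with $\mu=\|T\|$.

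\textbf{(K4)} \cite{BBO,BOS}, \cite[Theorem 1.1 and Section 2.1]{PS} If the $v_\eps$ are moreover critical points in dimension four, then $\eps^{-2}W(v_\eps)$ is locally bounded in $L^1$, and $\mu=\mu_0+|A|^2dx$ with $A$ a harmonic $1$-form. The support of $\mu_0$ has locally finite $\mathcal H^2$ measure. It is the local Hausdorff limit of $\{|v_\eps|\le\sigma\}$ for every $\sigma\in(0,1)$.

\textbf{(K5)} \cite{Mo} A two-dimensional area-minimizing integral cone in $\R^4$ is a sum of complex lines for some orthogonal complex structure.

Let $e$ be a unit vector, $e^\perp$ its component normal to $T$, and $\mu_e$ the limit of $|\pa_ev_\eps|^2/(\pi|\log\eps|)$. Applying (K3) after a dilation in the direction $e$, in the spirit of \cite{SaSe}, we get
\begin{equation}\label{stretch}
\mu+\tfrac12(\kappa^2-1)\mu_e\ge\big(1+(\kappa^2-1)|e^\perp|^2\big)^{1/2}\|T\|\qquad\text{for all }\kappa>0 .
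\end{equation}

The first lemma is a form of the results of \cite{ABO,LR} without boundary conditions.

\begin{lem}\label{blow}
Let $v_\eps$ be local minimizers of $E_\eps$ in balls exhausting $\R^4$, with $\limsup E_\eps(v_\eps;B_r)/|\log\eps|\le Cr^2$ for all $r\ge1$. Then $T$ is area-minimizing, $\mu=\|T\|$ and $\mu_e=|e^\perp|^2\|T\|$. The sets $\{|v_\eps|\le\sigma\}$ converge to $\operatorname{spt}T$.
\end{lem}

\begin{proof}
The growth bound forces $A=0$ in (K4). Let $T'$ be an integral cycle equal to $T$ outside a cube $K$, and let $v_\eps'$ be a recovery sequence for $T'$. Take a much larger cube, and a grid of mesh $\tau$ on its boundary. Since $\mathcal H^3(\operatorname{spt}\mu)=0$, almost every translate of the $1$-skeleton misses $\operatorname{spt}\mu$. Averaging over translations of size at most one, we can therefore arrange the following, for both maps. The energy is $o(|\log\eps|)$ on the $1$-skeleton, and at most $C\tau^{k-3}|\log\eps|$ on the $k$-skeleton for $k=2,3$. The degree on the boundary of each $2$-face is its intersection number with $T$.

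Hence $v_\eps'/v_\eps$ has a logarithm on the $1$-skeleton. We join the two maps across a shell of thickness $\tau$. On the products of the edges with $[0,\tau]$ we interpolate modulus and phase. On the remaining cells, of dimension $3$ and then $4$, we use the $0$-homogeneous extension. The shell has energy at most $(C\tau+o(1))|\log\eps|$. Minimality and $\mu\ge\|T\|$ give $\mu(K)\le\|T'\|(K)+C\tau$. So $\mu=\|T\|$ and $T$ is minimizing. Now \eqref{stretch} is an equality at $\kappa=1$, and differentiating there gives the formula for $\mu_e$.
\end{proof}

\begin{lem}\label{dens}
Let $0<\kappa'<\kappa\notin\mathbb N$. There is $s_0$ with the following property. If $u$ is a local minimizer in $B_{e^S}(x)$ and $F_x(S)\le\pi^2\kappa'S$, then $F_x(s)\le\pi^2\kappa s$ for $s_0\le s\le S$.
\end{lem}

\begin{proof}
Otherwise there are minimizers for which the last solution $s_k\le S_k$ of $F_{x_k}(s)=\pi^2\kappa s$ tends to infinity. By monotonicity $\kappa'S_k\ge\kappa s_k$. We apply Lemma \ref{blow} at the scale $\exp(s_k+\sqrt{s_k})$. The limit satisfies $\|T\|(B_r)=\kappa\pi r^2$ for all $r$. It is thus a minimizing cone of non-integer density, against (K5).
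\end{proof}

From now on $u$ is as in Theorem \ref{main}, and constants may depend on $u$. By the two lemmas and (K5),
\[
d:=\lim_{s\to\infty}\frac{F_x(s)}{\pi^2s}
\]
exists, is an integer, and does not depend on $x$. If $d=0$, the sets $\{|u|\le\sigma\}$ are empty, so $|u|=1$ and $u$ is constant. We assume $d\ge1$. Lemma \ref{dens} and (K4) give
\begin{equation}\label{univ}
E(u;B_r(x))\le Cr^2\log r,\qquad\int_{B_r(x)}W(u)\le Cr^2\qquad(x\in\R^4,\ r\ge2).
\end{equation}
So Lemma \ref{blow} applies to $u(x_k+r_k\,\cdot)$ for any $x_k$ and any $r_k\to\infty$. We call the resulting current a \emph{blow-down}.

Let $Z=\{|u|\le\frac12\}$, and write $u=|u|e^{i\theta}$ locally outside $Z$. For a co-oriented plane $P$, let $\theta_P$ be the angle around $P$.

\begin{lem}\label{far}
(i) Where $\rho=\dist(\cdot,Z)\ge1$, we have $|\nabla^k\theta|\le C_k\rho^{-k}$ for $k\ge1$ and $|\nabla^k(1-|u|)|\le C_k\rho^{-2-k}$ for $k\ge0$.

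(ii) If a blow-down is a sum of planes $\sum m_lP_l$, the rescaled forms $d\theta$ converge to $\sum m_l\,d\theta_{P_l}$, smoothly away from the planes.

(iii) For $\gamma\in(0,1)$ there are $\eta_0,C>0$ as follows. Let $x_0\in P$ and $r^{-\gamma}\le\eta\le\eta_0$. Suppose that $\dist(\cdot,P)\le\eta t(t/r)^\gamma$ on $Z\cap B_t(x_0)$ for all $t\ge r$, and that $u$ has degree one around $P$ in $B_{2r}(x_0)$ at distance $r$. Then
\[
|\nabla\theta-\nabla\theta_P|\le C\eta/r\qquad\text{in }B_{2r}(x_0)\cap\{\dist(\cdot,P)\ge r/4\}.
\]
\end{lem}

\begin{proof}
Let $A=\chi(|u|)\,d\theta$, where $\chi=0$ near $0$ and $\chi=1$ on $[\frac12,1]$. Then $|dA|\le C1_Z$, $|A-ju|\le C(1-|u|)|\nabla u|$ and $d^*ju=0$. By \eqref{univ}, on every ball of radius $r\ge2$,
\[
\int|dA|+\int|A-ju|^2\le Cr^2,\qquad\int|A-ju|\le Cr^2\sqrt{\log r}.
\]
We claim that the Hodge decomposition
\begin{equation}\label{BS}
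A=\mathcal K*dA+\mathcal R(A-ju)
\end{equation}
holds, where $\mathcal K$ is the Biot--Savart kernel, homogeneous of degree $-3$, and $\mathcal R=d\Delta^{-1}d^*$ is a Calder\'on--Zygmund operator. Indeed, by the bounds above both terms converge, and the mean of their modulus on any ball of radius $r$ is at most $C/r$. The two sides differ by a harmonic form whose means on large balls tend to zero, and hence coincide.

In a ball of radius $\rho$ that misses $Z$ we have
\[
\operatorname{div}(|u|^2\nabla\theta)=0,\qquad\big(-\Delta+|u|(1+|u|)\big)(1-|u|)=|u||\nabla\theta|^2 .
\]
The mean of $|\nabla\theta|$ is at most $C/\rho$. For large $\rho$, Lemma \ref{blow} shows that $|u|$ is close to $1$ in the half ball. The usual $W^{1,p}$ and Schauder bootstrap for this system (see \cite{BBH,BOS}) gives (i). Item (ii) follows by passing to the limit in \eqref{BS}.

For (iii), the last term of \eqref{BS} is $O(r^{-2}\sqrt{\log r})=O(\eta/r)$, by (i) and the $L^1$ bound. Let $r^*=c\,r\eta^{-1/\gamma}$, with $c$ such that $Z\cap B_{2r^*}(x_0)$ lies within $r^*/10$ of $P$. Cutting off $\mathcal K$ at distance $r^*$ produces an error $C/r^*\le C\eta/r$. By the constancy theorem, in this region the cycle $dA$ projects orthogonally onto $2\pi P$. The homotopy formula bounds the effect of the projection by $C\sum t^{-4}\cdot t^2\cdot\eta t(t/r)^\gamma\le C\eta/r$, where the sum is over $t=2^kr$, $k\ge0$. Finally $\mathcal K*2\pi P=d\theta_P$.
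\end{proof}

\section{Improvement of flatness}\label{s3}

In this section we estimate, where the density is one, the quantity
\[
\beta(x,r)=\min_{P\ni x}\ \frac1r\sup_{Z\cap B_r(x)}\dist(\cdot,P),\qquad x\in Z .
\]
By Lemma \ref{blow}, for large $r$ the set $Z\cap B_r(x)$ does not lie within $cr$ of a line. Hence the optimal planes at scales $r$ and $2r$ differ by at most $C\beta(x,2r)$.

\begin{prop}\label{flat}
Let $\gamma\in(0,1)$ and $\rho\ge2$. If $F_x(\log\rho)\le\frac32\pi^2\log\rho$ for all $x\in B_\rho(x_0)$, then
\[
\beta(x,r)\le C_\gamma\big(r^{-\gamma}+(r/\rho)^\gamma\big)\qquad\text{for all }x\in Z\cap B_{\rho/2}(x_0),\ r>0 .
\]
\end{prop}

\begin{proof}
Let $\omega(x,r)=r^{-\gamma}+(r/\dist(x,\pa B_\rho(x_0)))^\gamma$. Suppose that the supremum of $\beta/\omega$ over $x\in Z\cap B_\rho(x_0)$ and $r>0$ tends to infinity along a sequence of balls. Choose $(x_k,r_k)$ realizing half of it. As $\beta\le1$, we have $\omega(x_k,r_k)\to0$. By Lemma \ref{dens}, the blow-down at $(x_k,r_k)$ has density less than $2$ at infinity, so it is a plane of multiplicity one. Thus $\eta:=\beta(x_k,r_k)\to0$, while $\eta\gg r_k^{-\gamma}$.

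Rescale $B_{r_k}(x_k)$ to $B_1$, and put $\eps=1/r_k$. Use coordinates $(z,w)\in\C^2$ in which the optimal plane is $\{w=0\}$. Summing the tilts of the optimal planes, we find for $x,x'\in Z$, with $x$ in a fixed compact set,
\begin{equation}\label{height}
|w-w'|\le C\eta\,t\max(t,1/t)^\gamma\qquad\text{if }t\ge\max(|x-x'|,C\eps).
\end{equation}
Each slice $\{z\}\times D_1$ has degree one, so it contains a point $(z,w(z))\in Z$. By \eqref{height}, along a subsequence $w(z)/\eta$ converges locally uniformly to a continuous function $a$, independent of these choices, with $|a|\le C(1+|z|)^{1+\gamma}$.

We show that $a$ is harmonic. The tensor $\mathsf T_{ij}=e_\eps\delta_{ij}-\pa_iu\cdot\pa_ju$ is divergence free. We test it with $\chi(|w|)X$, where $\chi$ is a cut-off, $\phi\in C_c^\infty(\C)$ and
\[
X=\phi(z)\,\pa_{w_1}-w_1\nabla\phi(z).
\]
The mixed terms cancel. With $p,q$ running over the $z$-directions, we get
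\[
\int\chi\,w_1\mathsf T_{pq}\,\pa_{pq}\phi=\int\mathsf T(X,\nabla\chi).
\]
The right side vanishes for the map $w/|w|$, so it is $O(\eta)$ by Lemma \ref{far}.

Let $r_*=\eta^{\gamma'}$ with $1<\gamma'<1/\gamma$. For $r=|w-w(z)|\ge r_*$, we apply Lemma \ref{far}(iii) to the horizontal plane through $(z,w(z))$, with $C\eta r^{-\gamma}$ in place of $\eta$. This gives $\mathsf T_{pq}=\delta_{pq}/(2r^2)+O(\eta r^{-2-\gamma})$. By oddness, the integral of $\chi\,(w-w(z))\mathsf T_{pq}\pa_{pq}\phi$ over $\{r\ge r_*\}$ is $O(\eta)$. Over $\{r<r_*\}$ it is $O(r_*|\log\eps|)$. Therefore
\[
\int\chi\,w_1(z)\,\mathsf T_{pq}\,\pa_{pq}\phi=o(\eta|\log\eps|).
\]
By Lemma \ref{blow}, $\mathsf T_{pq}/(\pi|\log\eps|)$ converges to $\delta_{pq}$ times the area measure of $\{w=0\}$. So $a_1$ is harmonic, and likewise $a_2$. By its growth $a$ is affine. This means that $\beta(x_k,r_k)=o(\eta)$, a contradiction.
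\end{proof}

\section{A Liouville-type theorem for multi-valued functions}\label{s4}

We now study the functional that governs $Q$ nearby sheets. For $\lambda\ge0$ and a function $f=\{f_1,\dots,f_Q\}$ from $\overline{D_1}$ to unordered $Q$-tuples of complex numbers, let
\[
\D_\lambda(f)=\int_{D_1}\frac12\sum_i|\nabla f_i|^2-\lambda\sum_{i\ne j}\log|f_i-f_j| .
\]
The second term is omitted when $\lambda=0$. We call $f$ \emph{admissible} if it is continuous, it has local branches in $H^1\cap C^0$ outside a finite set, and both sums are integrable.

A \emph{loop} is a $Q$-tuple $a$ of functions $a_i\in H^1_{loc}(\R;\C)$ that are permuted by $t\mapsto t+2\pi$. Its cone is $\hat a(re^{it})=ra(t)$. For $\lambda>0$, let $m_\lambda(a)$ be the infimum of $\D_\lambda$ over admissible $f$ with boundary loop $a$. Let $m_0(a)$ be the least lower limit of $\D_0(f^n)$ over admissible $f^n$ whose boundary loops have no collisions and converge in $H^1$ to a labelling of $a$.

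These values do not change if we also require $|f|\le B|z|$ for some $B$. Indeed, we can multiply $f$ by $\min\{1,(r/\kappa)^\kappa,r/r_0\}$ and let $r_0\to0$, then $\kappa\to0$.

\begin{prop}\label{model}
(i) If $\D_0(\hat a)\le m_0(a)$, then each $a_i$ is a linear combination of $e^{it}$ and $e^{-it}$. Any two of them either coincide or never meet.

(ii) If $\lambda>0$ and $\D_\lambda(\hat a)=m_\lambda(a)<\infty$, then $Q=1$ and $a$ is such a linear combination.
\end{prop}

Part (ii) rests on an inequality for polynomials.

\begin{lem}\label{hodge}
Let $p$ be a monic polynomial of degree $Q\ge2$ with simple roots, and let $\deg q\le Q-2$. Set
\[
k(\tau)=\frac1{2\pi}\int_0^{2\pi}\sum_{p(w)=\tau e^{i\alpha}}\Big|\frac{q(w)}{p'(w)}\Big|^2d\alpha .
\]
Then $\int_0^\infty(k(\tau)-k(0))\,\tau^{-1-2/Q}\,d\tau\le0$.
\end{lem}

\begin{proof}
Put $\mu=1/Q$ and $\sigma=q\,p^{-1-\mu}dw$. This is a closed form on $\{p\ne0\}$, with values in the flat unitary line bundle defined by $p^{-\mu}$. It is square integrable near infinity. For such forms let
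\[
I(\sigma)=\tfrac i2\int\sigma\wedge\bar\sigma .
\]
The integrand is non-negative for forms of type $(1,0)$ and non-positive for forms of type $(0,1)$.

Near the root $a_i$, write $q/p'=\sum_{n\ge0}b_{in}p^n$. There $\sigma$ has the primitive $g=\sum_nb_{in}p^{n-\mu}/(n-\mu)$. Let $\sigma'=\sigma-d(\chi g)$, where $\chi$ is a cut-off equal to $1$ near the roots. Then $\sigma'$ is closed, lies in $L^2$, and vanishes near the roots. We apply the area formula and Stokes' theorem on $\{|p|>\tau_0\}$, with $\tau_0$ small. The mixed terms vanish, and
\[
2\pi\int_{\tau_0}^\infty k(\tau)\tau^{-1-2\mu}d\tau=\frac i2\int_{|p|>\tau_0}\sigma\wedge\bar\sigma=I(\sigma')-\pi\sum_{i,n}\frac{|b_{in}|^2\tau_0^{2(n-\mu)}}{n-\mu}.
\]
The terms with $n=0$ contribute $\pi k(0)\tau_0^{-2\mu}/\mu$, and the others tend to zero. So the integral in the statement equals $I(\sigma')/2\pi$.

Let $\sigma''$ be the component of $\sigma'$ orthogonal to the differentials of compactly supported sections. By Stokes' theorem $I(\sigma')=I(\sigma'')$. The form $\sigma''$ is closed and coclosed, so its $(1,0)$ part is $\phi\,p^{-\mu}dw$ with $\phi$ holomorphic and $\int|\phi|^2|p|^{-2/Q}<\infty$. Then $\phi$ is entire, and $\phi=0$ because $|p|^{-2/Q}\sim|w|^{-2}$ at infinity. Hence $I(\sigma'')\le0$.
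\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
(i) A cycle of $n$ branches has an expansion $\sum c_ke^{ikt}$ with $k\in\frac1n\mathbb Z$. Its cone has energy $\pi n\sum\frac12(1+k^2)|c_k|^2$. The harmonic extension $\sum c_kr^{|k|}e^{ikt}$ has energy $\pi n\sum|k||c_k|^2$. Truncating the series and perturbing the coefficients generically, we obtain admissible harmonic extensions of loops without collisions. Hence $c_k=0$ unless $|k|=1$.

This applies to every labelling. If two different branches met, exchanging them at the meeting point would give a labelling with a corner, which is impossible.

(ii) For $Q=1$ the same comparison applies. Suppose that $Q\ge2$. We use the identity
\begin{equation}\label{jensen}
\frac1{2\pi}\int_0^{2\pi}\log|v-\tau e^{i\alpha}|\,d\alpha=\log\max(|v|,\tau).
\end{equation}

First, $a$ has no collisions. Suppose that $a_1(t_0)=a_2(t_0)$. Add $\tau e^{i\alpha}\phi$ to $\hat a_1$, where $\phi$ is a cut-off equal to $1$ near $\frac12e^{it_0}$, and average over $\alpha$. The Dirichlet term increases by $C\tau^2$. By \eqref{jensen}, the other term decreases by at least a constant times the measure of $\{t\text{ near }t_0:|a_1-a_2|\le\tau/2\}$. This is much larger than $\tau^2$, since $|a_1-a_2|=o(|t-t_0|^{1/2})$. So there are no collisions, and $a$ is real analytic by the Euler--Lagrange equation.

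The mean of the branches decouples from the functional, so we may assume $\sum a_i=0$. By scaling, $\hat a$ is minimizing in every disc $D_K$. Let $P(z,w)=\prod(w-\hat a_i(z))$, and let $f^\alpha(z)$ be the roots of
\[
P(z,w)=e^{i\alpha}\chi(|z|/K),
\]
where $\chi=1$ on $[0,\frac12]$ and $\chi(1)=0$. The critical values of $P(re^{it},\cdot)$ are $r^Qv_l(t)$, with $v_l(t)\ne0$. The pairs $(t,\alpha)$ with $\alpha=\arg v_l(t)$ for some $l$ form a compact subanalytic set of dimension one. So for large $K$ and almost every $\alpha$, the function $f^\alpha$ has finitely many branch points.

The derivative of a root in a direction $e$ is $-\pa_eP/\pa_wP$ where $\chi=1$. The polynomial $\pa_eP$ has degree at most $Q-2$ in $w$. For each $t$, and for $e$ radial or tangential, we apply Lemma \ref{hodge} to $p=P(e^{it},\cdot)$ and $q=\pa_eP(e^{it},\cdot)$, with $\tau=r^{-Q}$. It gives $\int_0^\infty(k(r^{-Q})-k(0))\,r\,dr\le0$. For $r\ge K/2$ the averaged Dirichlet density differs from that of $\hat a$ by $O(r^{-2Q})$, with or without the cut-off. Hence the average of $\D_0(f^\alpha)-\D_0(\hat a)$ on $D_K$ is at most $CK^{2-2Q}$.

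By the formula for the discriminant, $\sum_{i\ne j}\log|f_i^\alpha-f_j^\alpha|$ equals a constant plus $\sum_l\log|r^Qv_l-e^{i\alpha}\chi|$. By \eqref{jensen}, its integral increases on average by a positive amount that does not depend on $K$. For large $K$ this contradicts minimality.
\end{proof}

\section{Separation of the sheets}\label{s5}

Let $K_0=2\pi^2d+2$. We call $s$ \emph{good} if $\int_IF'\le K_0|I|$ for every open interval $I\ni s$. In this section and the next, $s$ runs through a sequence of good values tending to infinity. We pass to subsequences freely, and constants may depend on the sequence. Put
\[
\eps=e^{-s},\qquad g(\omega)=u(e^s\omega)\quad(\omega\in\S^3),\qquad Z_s=\{|g|\le\tfrac12\}.
\]
Our aim is the following description of $Z_s$.

\begin{prop}\label{sep}
Suppose that $F'(s)\le\pi^2d+o(1)$. Then $Z_s$ lies within $o(s^{-1/2})$ of $d$ great circles, around each of which $g$ has degree one. The distance between any two of them is much larger than $s^{-1/2}$, and is comparable to their Hausdorff distance.
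\end{prop}

Write $G_\eps(v)=E_\eps(v;\S^3)$. A path $(g_y)_{y\ge0}$ with $g_0=g$ defines the competitor $e^{s-y}\omega\mapsto g_y(\omega)$. So $F(s)$ is at most the \emph{cost}
\[
\int_0^\infty e^{-2y}\Big(G_{\eps e^y}(g_y)+\frac12\|\pa_yg_y\|_{L^2}^2\Big)dy .
\]
Differentiating the definition of $F$ gives $F'\ge G_\eps(g)-2F$. Thus, for every path,
\begin{equation}\label{epi}
F'(s)\ge G_\eps(g)-2\,\mathrm{cost}.
\end{equation}
On any portion of $\S^3$, the constant path costs at most half the energy of $g$.

\begin{lem}\label{local}
Let $\omega_s\in\S^3$ converge to $e$, and let $s^{-1/2}\le h\to0$. The blow-down at the point $e^s\omega_s$ and scale $e^sh$ is a finite sum of parallel, equally oriented planes containing the direction $e$. The rescaled sets $Z_s$ converge to their traces on the hyperplane orthogonal to $e$.
\end{lem}

\begin{proof}
Since $s$ is good, \eqref{mono} and \eqref{univ} bound the local integrals of $|\pa_eu|^2$, after rescaling, by $C(h^{-1}+h^2s)=o(s)$. By Lemma \ref{blow}, $T$ is the product of $\R e$ with a minimizing $1$-cycle in $\R^3$ of linear mass growth. Such a cycle is a finite sum of lines. Two lines with different oriented directions could be shortened by reconnecting their ends far away. Finally, $Z_s$ approaches every point of each line, because the degree around the line is non-zero.
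\end{proof}

A \emph{cluster} is a non-empty part of $Z_s$ that lies within distance $h$ of a great circle, where $s^{-1/2}\le h\to0$, while the rest of $Z_s$ is at distance much larger than $h$. We always choose the circle so that $h$ is as small as possible. We set
\[
M=sh^2\ge1,\qquad\lambda=\lim1/M,\qquad\hat\eps=\eps/h .
\]
By Lemma \ref{local}, the degree $Q$ of $g$ around a cluster is non-zero, and we orient the circle so that $Q\ge1$. By (K5), $Z_s$ is a union of clusters of total degree $d$.

Fix a cluster. We use the arc length $t$ on its circle, and a stereographic coordinate $w=h\zeta$ on the orthogonal hemispheres. For a large fixed $L$, the energy in the tube $\mathcal T=\{|\zeta|<L\}$ is
\begin{equation}\label{tube}
\iint\Big(1-\frac{h^2|\zeta|^2}2+O(h^4)\Big)\frac{|\nabla_\zeta v|^2}2+(1+O(h^2))\Big(\frac{W(v)}{\hat\eps^2}+\frac{h^2}2|\pa_tv|^2\Big)\,d\zeta\,dt .
\end{equation}
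By Lemmas \ref{local} and \ref{far}(ii), along any sequence of values of $t$ the vortices of $g(t,\cdot)$ subconverge to a $Q$-tuple $c$ in $\overline{D_1}$. Away from $c$, the slice converges smoothly to $\prod\frac{\zeta-c_i}{|\zeta-c_i|}$ up to a constant phase, and $h\,\pa_tg\to0$.

It follows that $g/(\zeta/|\zeta|)^Q$ extends from $|\zeta|=L$ to a nowhere vanishing factor on $\mathcal T$, independent of $\zeta$ on $D_{L/2}$, with $\zeta$-gradient $O(L^{-2})$ and $t$-derivative $o(1/h)$. Dividing by this factor, and multiplying competitors by it, changes the estimates below only by $O(1/L)+o(M)$. So we assume that all slices equal $(\zeta/|\zeta|)^Q$ on $\pa D_L$.

With $\|\cdot\|$ the norm of $L^2(D_L)$, define
\[
S(v)=E_{\hat\eps}(v;D_L)-\pi Q\log\frac1{\hat\eps},\qquad X(v)=\int_{\S^1}\Big(|S(v)|+\frac{h^2}2\|\pa_tv\|^2\Big)dt .
\]
By (K2), used with $\hat\eps$ and with $2\hat\eps$, we have $S\ge-C$ and $\hat\eps^{-2}\int W(v)\,d\zeta\le C(1+|S|)$.

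For a $Q$-tuple $b$ in a fixed bounded set, let $v_b=\prod U((\zeta-b_i)/\hat\eps)$ on $D_{L/2}$, joined to the boundary value by interpolating logarithms. If the $b_i$ are distinct, the classical computation \cite{BBH} gives
\begin{equation}\label{ren}
S(v_b)=Qc_U+\pi Q^2\log L-\pi\sum_{i\ne j}\log|b_i-b_j|+O(1/L)+o(1).
\end{equation}
If $b$ depends on a parameter, then $\|\dot v_b\|^2/s\to\pi\sum|\dot b_i|^2$. These quantities are dominated by $C_L(1+\sum|\log|b_i-b_j||)$ and $C\sum|\dot b_i|^2$, respectively.

\begin{lem}\label{glue}
Let $b$ be a loop with $|b_i|\le2$ and with integrable $\log|b_i-b_j|$, and let $2\pi/\tau$ be a large integer. Put $X=1+X(g)+X(v_b)$. There is a path $v$ from $g$ to $v_b$, on $0\le y\le\tau$, with
\[
\iint\Big(S(v)+\frac{h^2}2\|\nabla_{y,t}v\|^2\Big)dy\,dt\le C\tau\Big(X+\log\frac L\tau\Big)+CM\Xi+o(X).
\]
Here $\Xi=1/\tau$. If the vortices of $g$ converge uniformly to a loop $a$ with $|a_i-b_i|\le\tau$, we can take $\Xi=\tau(1+\int|a'|^2)$.
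\end{lem}

\begin{proof}
We first define a contraction of slices. Let $D(c_l,4\rho)\subset D_{L/2}$ be at most $Q$ disjoint discs, and let $\Omega=D_L\setminus\bigcup D(c_l,\rho)$. Consider slices $v$ that have prescribed degrees on the discs and satisfy $|v|=1+O(\hat\eps^2)$ and $|\nabla v|\le C/\dist(\cdot,\{c_l\})$ in $\Omega$. Fix one of them, $v_*$, and write $v=v_*e^\Phi$ in $\Omega$, with $\Phi=0$ on $\pa D_L$. Inside each $D(c_l,2\rho)$, interpolate $\Phi$ to its mean over the annulus, so that it is constant on $D(c_l,\rho)$.

For $0\le\mu\le1$, let $\Lambda_\mu$ dilate $D(c_l,2\mu\rho)$ onto $D(c_l,2\rho)$, retract the remaining annulus radially onto $\pa D(c_l,2\rho)$, and be the identity elsewhere. Set
\[
v^\mu=(v\,e^{-(1-\mu)\Phi})\circ\Lambda_\mu .
\]
Then $v^1=v$, and $v^0$ does not depend on $v$. The dilation preserves the Dirichlet energy and lowers the potential energy. Hence
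\begin{gather*}
S(v^\mu)\le S(v)+C\log\frac L{\rho\mu},\qquad\|\pa_\mu v^\mu\|^2\le C\rho^2(s+|S(v)|)+C_{\rho,L},\\
\|\dot v^\mu\|^2\le C\mu^2\big(\|\dot v\|^2+C_{\rho,L}\sup\nolimits_\Omega|\dot v|^2\big).
\end{gather*}
In our applications the terms containing $C_{\rho,L}$ contribute $o(1)$ after multiplication by $h^2$.

Divide $[0,\tau]\times\S^1$ into squares of side $\tau$. Choose the grid so that $\tau\sum|S|\le CX$, where the sum is over its vertices. On each edge $[0,\tau]\times\{t\}$, contract $g(t,\cdot)$ and then expand to $v_{b(t)}$. Then fill each square, with $\mu$ as its radial coordinate, by contracting its boundary slices.

In general we use the single disc with centre $0$ and $\rho=4$. Under the additional assumption we take $\rho\simeq\tau$ on an edge, and $\rho\simeq\tau+\operatorname{osc}_Ia$ on the square over an arc $I$. Suitable discs are obtained by merging discs around the points $a_i$ at most $Q$ times. In both cases $\sum\rho^2\le C\Xi$. Summing the estimates gives the result.
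\end{proof}

\begin{lem}\label{cluster}
The vortices of the slices $g(t,\cdot)$ converge uniformly to a loop $a$ with $\D_\lambda(\hat a)<\infty$. For every $\eta>0$ there are $L$ and a path, constant outside $\mathcal T$, whose cost in $\mathcal T$ is eventually at most
\begin{equation}\label{gain}
\frac12E_\eps(g;\mathcal T)-\frac{\pi^2}2Q-\pi M\big(\D_\lambda(\hat a)-m_\lambda(a)-\eta\big).
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: $X(g)\le CM+C_L$.} Join $g$ to $v_b$ by Lemma \ref{glue}, where $b$ is a constant tuple of distinct points, and then keep the path constant. By \eqref{epi}, \eqref{tube} and $F'\le K_0$,
\[
X(g)\le(C\tau+o(1))X(g)+CM/\tau+C_L .
\]
It suffices to take $\tau$ small.

\emph{Step 2: the limit loop.} By Step 1, the energy of $g$ in the variables $(t,\zeta)$ is $O(s)$. Let $T,\mu,\mu_e$ be given by (K3), with $e=\pa_t$, and let $(\xi_t,\xi_\zeta)$ be the unit tangent of $T$. Since $\int S=o(s)$, the measure $\mu-\frac12\mu_e$ has mass $2\pi Q=\int\xi_t\,d\|T\|$. Letting $\kappa\to0$ in \eqref{stretch} gives $\xi_t\ge0$ and $\mu-\frac12\mu_e=\xi_t\|T\|$. Subtracting this identity, dividing by $\kappa^2$ and letting $\kappa\to0$ again gives $\mu_e\ge|\xi_\zeta|^2\xi_t^{-1}\|T\|$.

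So $\xi_t>0$ almost everywhere, and the closed curves that make up $T$ are the graphs of a loop $a$. Moreover
\begin{equation}\label{lsc}
\liminf\frac1s\int\|\pa_tg\|^2\ge\pi\int\sum|a_i'|^2,\qquad\frac1{2s}\iint|\zeta|^2|\nabla_\zeta g|^2\to\pi\int\sum|a_i|^2 .
\end{equation}

\emph{Step 3: uniform convergence.} By flat convergence, the vortices of $g(t',\cdot)$ converge to $a(t')$ for almost every $t'$. Suppose that $t_s\to t$ and that the vortices of $g(t_s,\cdot)$ converge to $c\ne a(t)$. There is a closed annulus, disjoint from $c$ and $a(t)$, whose circles enclose different numbers of points of the two tuples. Take a generic $t'$ near $t$. For each circle $\Gamma$ of the annulus, apply (K2) on $[t_s,t']\times\Gamma$, with $t$ dilated by $1/\kappa$. Lemma \ref{local} provides collars of width $h$ without vortices. Integrating over the circles gives
\[
c_0\le C\big(|t-t'|/\kappa+\kappa\big),
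\]
with $c_0>0$ independent of $t'$ and $\kappa$. This is false for $\kappa=|t-t'|^{1/2}$ small.

\emph{Step 4: comparison.} For a loop $b$ put
\[
\mathcal G(b)=\int_{\S^1}\frac12\sum(|b_i'|^2-|b_i|^2)-\lambda\sum_{i\ne j}\log|b_i-b_j| .
\]
Outside small discs around the $a_i(t)$, the slice $g(t,\cdot)$ converges smoothly. If these points are distinct, the minimality of $U$ in the discs shows that $S(g(t,\cdot))$ is at least the right side of \eqref{ren} with $b=a(t)$. If they are not distinct, (K2) in the discs gives $S(g(t,\cdot))\to\infty$. By Fatou's lemma, \eqref{tube} and \eqref{lsc}, we find that $\mathcal G(a)<\infty$ and
\[
E_\eps(g;\mathcal T)\ge E_*+\pi M(\mathcal G(a)-o(1))-C/L,
\]
where $E_*=2\pi(\pi Q\log(1/\hat\eps)+Qc_U+\pi Q^2\log L)$.

Take an admissible $f$ that nearly realizes $m_\lambda(a)$, with $|f|\le B|z|$, and let $L\gg B$. Put $b(y,t)=e^yf(e^{-y+it})$. Join $g$ to $v_{b(0)}$ by the second case of Lemma \ref{glue}. When $\lambda=0$, we choose $f$ after $\tau$, so that $|a-b(0)|\le\tau$. Then follow $v_{b(y)}$, with core size $\hat\eps e^{\min(y,Y)}$ for a large $Y$. Enlarging the cores lowers the energy of a slice by $\pi Qy$ for $y\le Y$, and $2\pi\int_0^\infty\pi Qy\,e^{-2y}dy=\pi^2Q/2$. By \eqref{ren} and dominated convergence, the cost is at most
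\[
\frac{E_*}2-\frac{\pi^2}2Q+\pi M\int_0^\infty e^{-2y}\Big(\mathcal G(b(y))+\frac12\int\sum|\pa_yb_i|^2\Big)dy,
\]
up to an arbitrarily small multiple of $M$. An integration by parts shows that the last integral equals
\[
\D_\lambda(f)-\frac12\int\sum|b_i(0,t)|^2dt-\frac\pi2\lambda Q(Q-1).
\]
For $f=\hat a$ it equals $\mathcal G(a)/2$. This proves \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sep}]
If a cluster has $M\to\infty$, then \eqref{epi} and \eqref{gain} give $\D_0(\hat a)\le m_0(a)$, and Proposition \ref{model}(i) applies. Each graph $w=ha_i(t)$ is a great circle up to $O(h^3)$. The $a_i$ are not all equal, by the minimality of $h$. So the cluster splits into clusters of smaller degree, whose mutual distances are everywhere comparable to $h\gg s^{-1/2}$.

After finitely many splittings, all clusters have $\lambda>0$. We use \eqref{gain} in all of them at once. Since $F'\le\pi^2d+o(1)$, inequality \eqref{epi} gives $\D_\lambda(\hat a)=m_\lambda(a)$ for each cluster. Proposition \ref{model}(ii) concludes the proof.
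\end{proof}

\section{The density at infinity}\label{s6}

This section is devoted to the main step.

\begin{prop}\label{one}
We have $d=1$.
\end{prop}

Assume that $d\ge2$, and consider a sequence as in Proposition \ref{sep}. Let $\delta$ be the least distance between the $d$ circles, and put $n=1/(s\delta^2)$, so that $c/s\le n\to0$. We shall prove that
\begin{equation}\label{goal}
F(s)\le\pi^2ds+C\log(2/\delta),\qquad F'(s)\ge\pi^2d+cn .
\end{equation}

Let $\ell=e^{-\sqrt s}$. We call errors of size $O(\ell^c)$ \emph{negligible}. Let $\tilde U$ be $U$ with its modulus modified on $\{|w|\ge1/\ell\}$, so that it equals $1$ on $\{|w|\ge2/\ell\}$. This has a negligible effect on its energy.

The $i$-th circle spans the kernel of a map $z_i:\R^4\to\C$ that is an orthogonal projection followed by an isometry. We orient $z_i$ according to $g$, and put
\[
V=\prod_i\tilde U(z_i/\eps),\qquad\theta_0=\sum_i\arg z_i .
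\]
Near the $i$-th circle we use the coordinates $(t,w)$ of Section \ref{s5}. Let $b=(b_1,\dots,b_d)$ be $2\pi$-periodic functions. Let $V_b$ be the image of $V|_{\S^3}$ under the diffeomorphism given near each circle by $(t,w)\mapsto(t,w+\chi(|w|/\delta)b_i(t))$, where $\chi$ is a cut-off supported in $[0,\frac14]$. Let $V_b^y$ be the same map with $\eps e^y$ in place of $\eps$. We consider $b$ and $\varphi:\S^3\to\R$ such that
\begin{equation}\label{class}
|b|=o(s^{-1/2}),\qquad|b'|=o(1),\qquad|\nabla\varphi|\le\ell^{-2},
\end{equation}
and we set $\N=n+s\|b\|_{H^1}^2+\|\nabla\varphi\|_2^2$.

\begin{lem}\label{expand}
Uniformly for $0\le y\le\sqrt s$,
\[
G_{\eps e^y}(V_b^ye^{i\varphi})=G_\eps(V)-2\pi^2d\,y+\mathcal Q(b,\varphi)+o(\N),
\]
where
\[
\mathcal Q(b,\varphi)=\sum_k\int_{\S^1}\Big(\frac{\pi s}2(|b_k'|^2-|b_k|^2)+\mathfrak f_k\cdot b_k\Big)+\frac12\|\nabla\varphi\|_2^2
\]
and $\mathfrak f_k(t)=2\pi i\,\nabla_w(\theta_0-\arg z_k)(t,0)=O(1/\delta)$.
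\end{lem}

\begin{proof}
For $b=\varphi=0$ this follows from (K1). Next let $\varphi=0$, and pull back the metric by the diffeomorphism. Where $\nabla\chi\ne0$, each slice has energy $O(1)$ and the distortion is $O(|b|/\delta+|b'|)$. The nonlinear terms there are $O(\|b\|_{H^1}^2/\delta^2)=o(\N)$. Where $\chi=1$, the weight $1-\frac12|w|^2+\cdots$ of $\frac12|\nabla_wV|^2$ is evaluated at $w+b$, and $\pa_t$ becomes $\pa_t-b'\cdot\nabla_w$. This gives the quadratic terms of $\mathcal Q$, up to $o(s\|b\|_{H^1}^2)$.

The linear term is the stress tensor of $V$ tested with the displacement. In a tube of radius $\eps^{1/2}$ it is negligible, since the contribution of the single vortex vanishes by oddness. Outside these tubes the tensor is divergence free, because $\theta_0$ is harmonic. Its flux through their boundaries gives $\sum\int\mathfrak f_k\cdot b_k$, up to a negligible error.

It remains to estimate $\int jV_b\cdot\nabla\varphi$. This is negligible for $b=0$, as $\operatorname{div}\nabla\theta_0=0$. In general we pull back again. The region $|w|\le\ell^3$ is negligible by \eqref{class}. The rest contributes at most $C(\delta^{-1}+|\log\ell|^{1/2})\|b\|_{H^1}\|\nabla\varphi\|_2=o(\N)$.
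\end{proof}

\begin{lem}\label{replace}
After rotating the circles by $o(s^{-1/2})$, there are $b,\varphi$ satisfying \eqref{class} with the following properties. The $b_i$ have no Fourier modes $e^{\pm it}$. The map $g$ can be joined to $V_be^{i\varphi}$ in time at most $\ell$ and at negligible cost. Finally, $G_\eps(V_be^{i\varphi})\le G_\eps(g)+o(\N)$.
\end{lem}

\begin{proof}
We measure lengths in units of $e^s$. At points of $Z_s$, the blow-down at scale $s^{-1/2}$ is a plane of multiplicity one. Proposition \ref{flat} gives $\beta(x,r)\le C(r\sqrt s)^{1/2}$ for $r\ge\ell^2$. The tilts are summable. So for $\ell^2\le r\le s^{-1/2}$, the optimal planes are $o(1)$-close in direction to $\ker z_i$, and in particular they are transversal to $\S^3$.

Select a point of $Z_s$ in each slice, and mollify in $t$ at scale $\ell$. We obtain curves $\Gamma_i=\{w=b_i(t)\}$ that satisfy the first two bounds in \eqref{class} and $|b_i''|\le\ell^{-2/3}$. The set $Z_s$ lies within $\ell^{4/3}$ of $\Gamma=\bigcup\Gamma_i$. By the implicit function theorem, small rotations of the circles remove the modes $e^{\pm it}$.

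At distance at least $\ell^{7/6}$ from $\Gamma$ we may assume $|g|=1$, by Lemma \ref{far}(i). There $g=V_be^{i\varphi}$, and $\varphi$ is single-valued since the degrees on the meridians agree. Let $I(r)$ be the integral of $|\nabla\varphi|^2$ over $\{\dist(\cdot,\Gamma)>r\}$. We have $c/s\le n+I\le Cs$, and $[\ell^{7/6},\ell]$ contains $c\sqrt s$ dyadic intervals. So some $r$ in this range satisfies
\begin{equation}\label{pigeon}
I(r)-I(2r)=o(n+I(2r)).
\end{equation}
In each normal disc of $\Gamma$ of radius $2r$, interpolate $\varphi$ to its mean over the outer annulus, so that it is constant on the disc of radius $r$. This defines $\varphi$ on $\S^3$, with $|\nabla\varphi|\le C/r$. Its energy in the tubes of radius $2r$ is $o(\N)$.

The maps $g$ and $V_be^{i\varphi}$ agree outside these tubes. Composing each of them with $\Lambda_\mu$ in the normal discs joins them in time $r$, at cost $O(rs)$.

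In the tubes, Fermi coordinates are Euclidean up to a negligible error. On each normal disc, $V_b$ is a vortex composed with a linear map within $O(|b|^2+|b'|^2)$ of a rotation, up to a constant phase and a negligible error. Hence the energy of $V_be^{i\varphi}$ in the tubes is at most
\[
|\Gamma|\big(\pi\log(2r/\eps)+c_U\big)+C\int(|b|^2+|b'|^2)+Cs\int(|b|^4+|b'|^4)+o(\N).
\]
Both integrals are $o(\N)$.

For $g$, on the outer annulus of each disc we interpolate the phase to the polar angle plus a constant. The mixed term with the gradient of the polar angle integrates to zero. So by \eqref{pigeon} the total change in energy is $o(\N)$. The minimality of $U$ now shows that $g$ has energy at least $|\Gamma|(\pi\log(2r/\eps)+c_U)-o(\N)$ in the tubes.
\end{proof}

The next lemma is the opening of a crossing.

\begin{lem}\label{neck}
Suppose that the $z_i$ converge to pairwise independent holomorphic linear forms, for some orthogonal complex structure. Then there is a map $V'$, equal to $V$ outside $B_{1/3}$, with $E_\eps(V';B_1)\le E_\eps(V;B_1)-c_0/s$, where $c_0>0$.
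\end{lem}

\begin{proof}
We use $z=(z_1,z_2)$ as linear coordinates. Let $\chi(|z|)$ be a cut-off supported in $B_{1/3}$ and equal to $1$ for $|z|\le r_0$. For $c\in\C$ with $|c|\simeq1/s$, put
\[
f_c=z_1z_2-c\chi,\qquad\Sigma_c=\{f_c=0\},\qquad v_c=\big|\tilde U(\dist(\cdot,\Sigma_c)/\eps)\big|\,\frac{f_c}{|f_c|}.
\]
The distance is taken in the metric $|dz_1|^2+|dz_2|^2$. Put $v_0=\tilde U(z_1/\eps)\tilde U(z_2/\eps)$. We replace the factor $v_0$ of $V$ by $v_c$ and average over $\arg c$. We omit negligible errors.

\emph{The pair.} The Euclidean Dirichlet density is $|\nabla_{z_1}v|^2+|\nabla_{z_2}v|^2$ plus a mixed term. Since $v_{-c}(z_1,z_2)=-v_c(-z_1,z_2)$, the mixed term disappears on averaging. So, up to a constant Jacobian factor, we may compute as if the coordinates were orthonormal.

In $B=\{|z|<r_0\}$ the function $f_c$ is holomorphic and $|f_c'|=|z|$. The function $\psi=\log|f_c|$ is harmonic off $\Sigma_c$, and $|\nabla\psi|=|\nabla\arg f_c|$. We use (K1) in a tube of radius $\eps^{1/2}$ and Green's formula outside it. This gives
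\[
E_\eps(v_c;B)=\int_{\Sigma_c\cap B}\big(\pi s+c_U-\pi\log|z|\big)+\frac12\int_{\pa B}\psi\,\pa_r\psi .
\]
The boundary integral is a smooth radial function of $c$ near $0$, so it changes by $O(|c|^2)$. The area of $\Sigma_c\cap\{|z|<r\}$ is $A_c(r)=2\pi(r^4-4|c|^2)_+^{1/2}$. Hence $A_c(r_0)-A_0(r_0)=O(|c|^2)$, and
\[
\pi\int_0^{r_0}\frac{A_c(r)-A_0(r)}r\,dr=-\pi^3|c|+O(|c|^2).
\]
Outside $B$ the surface $\Sigma_c$ depends smoothly on $c$. The energy there has the form $s\alpha_1(c)+\alpha_2(c)$ with $\alpha_1,\alpha_2$ smooth, so its average changes by $O(s|c|^2)$. The total averaged change is at most $-\pi^3|c|+Cs|c|^2$.

\emph{The other planes.} They meet $\Sigma_c$ transversally, so they contribute only the terms $\int\nabla\arg f_c\cdot\nabla\arg z_l$, $l\ge3$. By the residue theorem, the average of $\nabla\arg f_c$ is $1_{\{|f_0|>|c|\chi\}}\nabla\arg f_0$. Each term therefore changes on average by
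\begin{equation}\label{inter}
-\int_{\{|f_0|<|c|\chi\}}\nabla\arg f_0\cdot\nabla\arg z_l .
\end{equation}
For $|z|\ge K|c|^{1/2}$, the domain consists of two tubes of radius $O(|c|/|z|)$. By oddness of the leading term, each cross-section contributes $O(|c|^2|z|^{-4})$. The total from this region is $O(|c|K^{-2})$.

We rescale the remaining region by $|c|^{1/2}$, pass to the holomorphic limit, and let $K\to\infty$. Then \eqref{inter}, divided by $|c|$, converges to the improper integral
\[
\int_{\R^4}\nabla\log^+\frac1{|f_0|}\cdot\nabla\log|z_l|=-2\pi\int_{\{z_l=0\}}\log^+\frac1{|f_0|}<0 .
\]
Taking $|c|$ to be a small multiple of $1/s$ proves the lemma.
\end{proof}

\begin{proof}[Proof of \eqref{goal}]
Start from the pair $(b,\varphi)$ of Lemma \ref{replace}, and follow the path
\[
(b,\varphi)+\kappa\min(y,1)\,(\dot b,\dot\varphi),
\]
with core size $\eps e^{\min(y,\sqrt s)}$. Suppose that \eqref{class} is preserved and that $\dot\N:=s\|\dot b\|_{H^1}^2+\|\dot\varphi\|_{H^1}^2\le C\N$. The kinetic term is at most $C\kappa^2\dot\N$, up to a negligible error. So Lemma \ref{expand} and \eqref{epi} give, with a constant $c_1>0$,
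\[
F'(s)-\pi^2d\ge-c_1\kappa\,D\mathcal Q(b,\varphi)[\dot b,\dot\varphi]-C\kappa^2\dot\N-o(\N).
\]
Write $\mathfrak f=\mathfrak f^1+\mathfrak f^\perp$, where $\mathfrak f^1$ consists of the modes $e^{\pm it}$, and denote means by $\langle\cdot\rangle$. We take $\kappa$ small, and choose first $(\dot b,\dot\varphi)=(2\langle b\rangle-b,\langle\varphi\rangle-\varphi)$, then $(\dot b,\dot\varphi)=(-\mathfrak f^1/s,0)$. We obtain
\begin{align}
F'(s)-\pi^2d&\ge c\big(s\|b\|_{H^1}^2+\|\nabla\varphi\|_2^2\big)-C\|\mathfrak f^\perp\|_2^2/s-o(\N),\label{d1}\\
F'(s)-\pi^2d&\ge c\|\mathfrak f^1\|_2^2/s-o(\N).\label{d2}
\end{align}
By \eqref{d1}, $\N\to0$. The linear path from $(b,\varphi)$ to $(0,\langle\varphi\rangle)$ then gives $F\le\frac12G_\eps(V)+C$. This is the first inequality in \eqref{goal}.

Suppose that $F'(s)\le\pi^2d+o(n)$. Then $\N\le Cn$ by \eqref{d1}, and $\delta\,\mathfrak f^1\to0$ by \eqref{d2}.

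Assume first that $\delta\to0$. Take the $m\ge2$ circles at distance $O(\delta)$ from a closest pair. They are graphs $w=\delta a_i(t)+o(\delta)$, where the $a_i$ are combinations of $e^{\pm it}$ that never meet. Then $\delta\,\mathfrak f_i\to-2\pi\sum_{j\ne i}(a_i-a_j)/|a_i-a_j|^2$. Consequently
\[
\sum_i\int\delta\,\mathfrak f_i^1\cdot a_i\to-2\pi^2m(m-1)\ne0,
\]
a contradiction.

So $\delta$ stays bounded below, and $n\simeq1/s$. By (K5), Lemma \ref{neck} applies. The limit of $\nabla\theta_0$ is invariant under $x\mapsto e^{it}x$, so $\mathfrak f^\perp\to0$. Now \eqref{d1} gives $s\|b\|_{H^1}^2+\|\nabla\varphi\|_2^2=o(1/s)$. We move linearly to $(0,\langle\varphi\rangle)$ in unit time, and fill the remaining ball with $V'e^{i\langle\varphi\rangle}$. The cost is at most $\frac12G_\eps(g)-\frac12\pi^2d-(c_0-o(1))/s$. This contradicts \eqref{epi}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{one}]
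Let $d\ge2$ and $H(s)=F(s)-\pi^2ds$, so that $H=o(s)$. There is $c\in(0,1)$ such that, for all large good $s$,
\begin{equation}\label{ode}
H'\ge c\min\{1,(1+H^+)^2/s\}.
\end{equation}
Indeed, a sequence violating this with $c\to0$ satisfies the assumption of Proposition \ref{sep}. Then \eqref{goal} gives $\delta^{-2}=o(\log^2(2/\delta))$, which is absurd.

The values that are not good form a union of open intervals on which $F'$ has mean greater than $K_0$. Any finite cover by intervals has a subcover with overlap at most two. So $F'$ has mean at least $K_0/2=\pi^2d+1$ on each component of this set, and no component is a half-line $(s_0,\infty)$. Replace $H$ by its affine interpolation on each component. The new function satisfies \eqref{ode} for almost all large $s$.

In particular $H'\ge c/s$, so $H\to\infty$. We cannot have $1+H\le\sqrt s$ for all large $s$, since then $-((1+H)^{-1})'\ge c/s$. Once $1+H\ge\sqrt s$ at a large $s$, this persists by \eqref{ode}. Hence $H'\ge c$ eventually. This contradicts $H=o(s)$ along the good values.
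\end{proof}

\section{$2$-dimensional symmetry}\label{s7}

We now pass from $d=1$ to exact symmetry. We need the coercivity theorem of Gravejat, Pacherie and Smets \cite{GPS}. For $\psi:\C\to\C$ let
\begin{gather*}
\mathcal E(\psi)=\lim_{r\to\infty}\big(E(\psi;D_r)-E(U;D_r)\big),\qquad\|\psi\|_*^2=\int|\nabla(\psi\bar U)|^2+(1-|U|^2)|\nabla\psi|^2,\\
\mathbf d(\psi)=\inf_{a\in\C,\,\alpha\in\R}\Big(\|e^{i\alpha}\psi(\cdot+a)-U\|_*+\big\||\psi(\cdot+a)|^2-|U|^2\big\|_2\Big).
\end{gather*}
Their result concerns maps with $\|\psi\|_*<\infty$ and $1-|\psi|^2\in L^2$. It states that $\mathcal E\ge0$, with equality only at translates and phase shifts of $U$, and that $\mathcal E\ge c\,\mathbf d^2$ whenever $\mathbf d$ is small.

\begin{proof}[Conclusion of the proof of Theorem \ref{main}]
\emph{Step 1: the slices.} Let $0<\nu\le\frac1{10}$. Since $d=1$, Lemma \ref{dens} and Proposition \ref{flat} give $\beta(x,r)\le Cr^{\nu-1}$ on all of $Z$. The directions of the optimal planes converge as $r\to\infty$, to a limit independent of $x$. We take this limit to be $\{w=0\}$. Then
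\[
|w-w'|\le C(1+|z-z'|)^\nu\qquad\text{for }(z,w),(z',w')\in Z .
\]
We may assume that each slice $u_z=u(z,\cdot)$ has degree one at infinity. Let $a(z)$ be the barycentre of $(\frac12-|u_z|)^+$. This weight has support of bounded diameter and mass bounded below, so $|\nabla a|\le C\|\nabla_zu_z\|_2$. For $|w-a(z)|\ge R_0$, Lemma \ref{far}(iii) gives
\begin{equation}\label{tail}
|\nabla_z\theta|+|\nabla_w(\theta-\arg(w-a))|\le C|w-a|^{\nu-2}.
\end{equation}
So $\theta-\arg w$ has a limit as $|w|\to\infty$, independent of $z$. We normalize it to be $0$.

The functions $\mathcal E(u_z)$ and $\|\nabla_zu_z\|_2$ are bounded. Our goal is to show that
\[
X(R)=\int_{D_R}\Big(\mathcal E(u_z)+\frac12\|\nabla_zu_z\|_2^2\Big)dz
\]
vanishes. We write $Y=RX'(R)$.

Suppose that $\psi=|\psi|e^{i(\arg w+\varphi)}$ for $|w|\ge R_0$, with $|\varphi|\le1$. Interpolate $\varphi$ to its mean on $D_{2R_0}\setminus D_{R_0}$, so that it is constant in $D_{R_0}$, and write
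\begin{equation}\label{dec}
\psi=e^{i\varphi}(U+\xi).
\end{equation}
Outside $D_{2R_0}$, the function $\xi$ is a real multiple of $U$.

By \eqref{tail} and Lemma \ref{far}(i), the centred slices $\psi=u_z(\cdot+a(z))$ have uniformly small tails in the norms above. They form a precompact family, on whose closure $\mathcal E$ is continuous. Hence $\mathbf d(u_z)^2\le C\mathcal E(u_z)$ for every $z$. When $\mathbf d(u_z)$ is small, the optimal translation is within $C\mathbf d(u_z)$ of $a(z)$, because $\|\cdot\|_*$ controls the local $H^1$ norm. Using Hardy's inequality, we deduce for the centred slices that
\begin{equation}\label{coer}
\|\nabla\varphi\|_2^2+\|\xi\|_{H^1}^2\le C\mathcal E(u_z).
\end{equation}

\emph{Step 2: competitors.} Fix a large $R$, and translate $w$ so that $a$ has mean zero on $\pa D_R$. On this circle $|a|\le CR^\nu$ and $|a|^2\le CY$. Let $\Psi_a(w)=w+\chi(|w|/R)a$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $z\in\pa D_R$, decompose $u_z\circ\Psi_{a(z)}$ as in \eqref{dec}, and let $p(z)=(a,\varphi,\xi)$. Define
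\[
q(p)=\frac{|a|^2}{R^2}+\|\nabla\varphi\|_2^2+\|\xi\|_{H^1}^2,\qquad[p]^2=|a|^2\log R+\|\varphi\|_2^2+\|\xi\|_2^2 .
\]
By \eqref{coer} and the bound $|\nabla u_z|\le C/(1+|w-a|)$,
\begin{equation}\label{par}
R\int_{\pa D_R}q(p)\le CY,\qquad[p(z)-p(z')]^2\le C\|u_z-u_{z'}\|_2^2+C|a(z)-a(z')|^2\log R .
\end{equation}

Conversely, a triple with the same pointwise bounds defines the slice $v=(e^{i\varphi}(U+\xi))\circ\Psi_a^{-1}$. It satisfies $\|\dot v\|_2\le C[\dot p]$ and $\mathcal E(v)\le Cq(p)$. In the latter estimate the linear terms vanish because $U$ is a solution. By \eqref{tail}, the families of slices constructed below can be joined to $u$ at large $|w|$, at arbitrarily small cost. So minimality gives, for these extensions of $p$ to $D_R$,
\begin{equation}\label{comp}
X(R)\le C\int_{D_R}[\nabla p]^2+q(p).
\end{equation}

\emph{Step 3: $X$ grows more slowly than any power.} Fix $z_0\in\pa D_R$, and let $p_*=(0,(1-\chi(|w|/R))\varphi(z_0),0)$. By \eqref{tail}, $q(p_*)\le CR^{2\nu-2}$ and $[p-p_*]^2\le CR^{3\nu}$. We interpolate linearly from $p$ to $p_*$ in an annulus of width $R^{1-\nu}$. By \eqref{par} and \eqref{comp}, for large $R$,
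\[
X\le CR^{-\nu}Y\log R+CR^{4\nu}\le\tfrac14RX'+CR^{4\nu}.
\]
Since $X\le CR^2$, integrating $(R^{-4}X)'$ from $R$ to infinity gives $X\le C_\nu R^{4\nu}$.

\emph{Step 4: $X\le CY$.} Now fix $\nu=\frac1{10}$, and extend $p$ harmonically. By convexity $\int_{D_R}q(p)\le CY$. By Douglas' formula and \eqref{par},
\[
\int_{D_R}[\nabla p]^2\le CY+C\log R\iint_{\pa D_R\times\pa D_R}\frac{|a(z)-a(z')|^2}{|z-z'|^2}.
\]
The pairs with $|z-z'|\le R/\log R$ contribute at most $CR\int_{\pa D_R}|\nabla a|^2\le CY$.

For the other pairs, we compare the phases of $u_z$ and $u_{z'}$ on $\{R^{1/4}<|w|<R^{1/2}\}$. The function $\arg(w-a(z))-\arg(w-a(z'))$ has mean zero on each circle. Its squared $L^2$ norm is at least $c|a(z)-a(z')|^2\log R$. Poincar\'e's inequality on the circles and \eqref{coer} give
\[
|a(z)-a(z')|^2\log R\le C\|u_z-u_{z'}\|_2^2+CR\big(\mathcal E(u_z)+\mathcal E(u_{z'})\big).
\]
So these pairs contribute at most $CY+C\log R\int_{\pa D_R}\mathcal E(u_z)\le CY$.

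Thus $X\le CRX'$ for large $R$. If $X\not\equiv0$, it grows at least like $R^{1/C}$, against Step 3. Hence $\nabla_zu=0$ and $\mathcal E(u_z)=0$, so $u$ is a planar vortex.
\end{proof}

\begin{proof}[Proof of Corollary \ref{reg}]
Let $x_\eps\in\Omega'$ be zeros of $u_\eps$. The maps $u_\eps(x_\eps+\eps\,\cdot)$ are locally bounded \cite[Section 2.1]{PS}. They subconverge smoothly to an entire local minimizer that vanishes at the origin. By Lemma \ref{dens} it satisfies \eqref{h}, so it is a planar vortex. Its differential at the origin has rank two, and the result follows.
\end{proof}

\section{The case of positive solutions}\label{s8}

\begin{proof}[Proof of Proposition \ref{pos}]
We have $1-|u|^2\ge0$ by \cite[Theorem 1.3]{FSS}. So $u_1$ and $u_2$ are bounded and superharmonic. Let $m_i=\inf u_i$. For $R\ge|x|$, the mean of $u_i-m_i$ on the ball of radius $R$ about the origin is at most $2^N(u_i(x)-m_i)$. It therefore tends to zero as $R\to\infty$.

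Testing the first equation with $\phi^2/u_1$ gives $\int(1-|u|^2)\phi^2\le\int|\nabla\phi|^2$. So the means of $1-|u|^2$ also tend to zero, and $m_1^2+m_2^2=1$. Since $u_i\ge m_i\ge0$ and $|u|\le1$, we conclude that $u_i\equiv m_i$.
\end{proof}

\end{document}
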